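\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\poly}{poly}

\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

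\begin{document}

\title[Hitting sets for the border of depth-three circuits]{Polynomial-size hitting sets for the border of depth-three circuits of bounded top fan-in}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a nonzero polynomial in $n$ variables over a field of characteristic zero, and suppose that $f$ is a limit of sums of $k$ products of $d$ affine forms. We construct a set of at most $n^3(3d)^{5k+5}$ rational points, independent of $f$, on which $f$ cannot vanish identically. Hence the border of depth-three circuits of bounded top fan-in has a deterministic polynomial-time black-box identity test. This answers a question of Dutta, Dwivedi, and Saxena, whose hitting set for circuits of size $s$ has $s^{2^{O(k)}\log\log s}$ points. Our set also works for an unbounded number of products, provided that their transcendence degree is at most $k$.
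\end{abstract}

\maketitle

\section{Introduction}

Let $\K$ be a field of characteristic zero and let $n,d,k \ge 1$. We study the polynomials that can be approximated by expressions
\begin{equation}\label{eq:circuit}
\sum_{i=1}^{k}\prod_{j=1}^{d}\ell_{ij}(x_1,\dots,x_n) \, ,
\end{equation}
where the $\ell_{ij}$ are \emph{affine forms}, i.e., polynomials of degree at most one. Denote by $X(n,d,k)$ the Zariski closure of the set of polynomials~\eqref{eq:circuit} with coefficients in the algebraic closure of $\K$. The problem is to find a small \emph{hitting set} for $X(n,d,k)$, that is, a set of points on which no nonzero element of $X(n,d,k)$ vanishes identically. We call a hitting set \emph{explicit} if a deterministic algorithm can list its points using a number of bit operations that is polynomial in the stated bound on its size. We prove that a polynomial size can be achieved for every fixed $k$.

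\begin{theorem}\label{th:main}
There is an explicit set $\cH \subset \Q^n$ of at most $n^3(3d)^{5k+5}$ points that is a hitting set for $X(n,d,k)$ over every field of characteristic zero.
\end{theorem}

Taking the closure changes the problem already for $k=2$, as the following observation of Kumar~\cite{Kum20} shows.

\begin{example}\label{ex:kumar}
Let $\lambda_1,\dots,\lambda_s$ be complex linear forms and let $q \ge 1$. The polynomial $T_\eps \coloneqq \prod_{i=1}^{s}(1+\eps\lambda_i^q)$ is a product of $sq$ affine forms, and
\[
\lim_{\eps \to 0}\frac{T_\eps-1}{\eps} = \lambda_1^q+\dots+\lambda_s^q \, .
\]
Thus $X(n,sq,2)$ contains all sums of $s$ powers of degree $q$, however large $s$ is.
\end{example}

An expression~\eqref{eq:circuit} is a depth-three circuit of top fan-in $k$, and $X(n,d,k)$ is the \emph{border} of this circuit class. Identity testing for the circuits themselves is well understood. Following work that began with~\cite{DS07,KS07}, Saxena and Seshadhri~\cite{SS12} constructed hitting sets of size $\poly(n)\,d^{O(k)}$ over every field. Agrawal, Saha, Saptharishi, and Saxena~\cite{ASSS16} gave another construction in characteristic zero, based on the Jacobian method of~\cite{BMS13}. These results do not cover the border, since a sequence of polynomials that are nonzero on $\cH$ can tend to a nonzero polynomial that vanishes on $\cH$.

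The best previous bound for the border is due to Dutta, Dwivedi, and Saxena~\cite{DDS21a}. For circuits of size $s$, their hitting set has size
\begin{equation}\label{eq:dds}
s^{2^{O(k)}\log\log s} \, .
\end{equation}
They obtained a polynomial size when $k$ is constant and $n = O(\log s)$. They asked whether the factor $2^{O(k)}$ in~\eqref{eq:dds} can be made polynomial in $k$, and whether a polynomial size is possible for all $n$. Theorem~\ref{th:main} answers both questions in characteristic zero. Up to the constant in the exponent, it matches the bound that is known without the closure. It also gives a quasi-polynomial size when $k$ is polylogarithmic in $s$, whereas~\eqref{eq:dds} does so only for $k = O(\log\log s)$.

By Example~\ref{ex:kumar}, any solution has to deal with sums of powers of linear forms. For these, the bound $s^{O(\log\log s)}$ of Forbes, Saptharishi, and Shpilka~\cite{FSS14} was recently made polynomial by Bhardwaj, Lakhani, Mukhopadhyay, Saptharishi, Shastri, and Sinhababu~\cite{BLM26}. Their result is a multiplicity estimate for polynomials with few linearly independent partial derivatives, and it is an ingredient of our proof (Proposition~\ref{pr:log}). It cannot be applied directly to the elements of $X(n,d,k)$, because the single product $x_1\cdots x_d$ has $2^d$ independent derivatives. Using it at the end of the recursion of~\cite{DDS21a} would still leave an exponent that is exponential in $k$. We also mention that Bhat, Dutta, Kaplan, Shpilka, and Shringi use annihilating differential operators to obtain hitting sets for the border of sums of $k$ \emph{powers} of polynomials from several classes; see the account in~\cite[Section~1.2]{KST26}.

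Our proof does not use the fact that the products in~\eqref{eq:circuit} are added together. For $1 \le k \le N$, let $\cA(n,N,k)$ be the set of all $g \in \C[x_1,\dots,x_n]$ that are algebraic over some field $\C(T_1,\dots,T_k)$, where
\[
T_i = \prod_{a=1}^{N}\ell_a^{\,e_{ia}}, \qquad e_{ia} \in \Z \, ,
\]
and $\ell_1,\dots,\ell_N$ are nonzero affine forms. We say that a polynomial $f$ is a \emph{limit} of a set of complex polynomials if some sequence from this set converges to $f$ coefficient by coefficient. The degrees along the sequence need not be bounded.

\begin{theorem}\label{th:general}
Let $1 \le k \le N$ and $D \ge 1$. The limits of $\cA(n,N,k)$ of degree at most $D$ have an explicit hitting set in $\Q^n$ of size at most
\[
16\,n^3kN^3\,(\ee N/k)^{4k}\,(D+1)^k \, .
\]
\end{theorem}

The exponents $e_{ia}$ do not appear in this bound. With $N = kd$, the theorem applies to limits of polynomials $C(T_1,\dots,T_m)$, where $C$ and $m$ are arbitrary and the $T_i$ are products of $d$ affine forms that together have transcendence degree at most $k$. This is the border of the depth-three model of~\cite{ASSS16}. In Appendix~\ref{app:sparse} we replace the affine forms by sparse polynomials, under the assumption that each variable occurs in few of them. This gives polynomial-size hitting sets for the border of multilinear depth-four circuits of bounded top fan-in.

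Hitting sets for $X(n,d,k)$ of size $\poly(n,d,k)$ exist by a dimension count in the manner of Heintz and Schnorr~\cite{HS80}, but we do not know how to construct them. We leave open the following two questions, as well as the case of positive characteristic.

\begin{question}
Does $X(n,d,k)$ have an explicit hitting set of size $c(k)\poly(n,d)$, where $c(k)$ depends only on $k$?
\end{question}

\begin{question}
Is a polynomial size still possible for fixed $k$ if the factors in~\eqref{eq:circuit} have degree two?
\end{question}

By the argument of Example~\ref{ex:kumar}, the second question includes the problem of hitting sums of powers of quadratic polynomials.

\subsection{Hitting sets and Noether normalization}

Closures of circuit classes are the basic objects of geometric complexity theory; we refer to~\cite{DL25} for a survey of what is known about them. Mulmuley~\cite{Mul17} related hitting sets for such closures to the deterministic construction of Noether normalizations. For general circuits, hitting sets for the closure can be computed in polynomial space~\cite{FS18,GSS19}. In our setting, Mulmuley's connection reads as follows.

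\begin{corollary}
Let $Y$ be a Zariski closed cone in $X(n,d,k)$, for instance the cone over the $k$th secant variety of the Chow variety of products of $d$ linear forms. Then the coordinate ring of $Y$ is a finite module over the subalgebra generated by the evaluations $f \mapsto f(p)$, where $p$ ranges over the set $\cH$ of Theorem~\ref{th:main}.
\end{corollary}

\begin{proof}
The evaluations are linear functions whose only common zero on $Y$ is the origin. By the Nullstellensatz, the ideal that they generate has finite codimension in the coordinate ring. Homogeneous representatives of a basis of the quotient generate the ring as a module, by induction on the degree.
\end{proof}

\subsection{Outline of the proof}

Suppose first that $f$ is a nonzero polynomial in algebraically independent products $T_1,\dots,T_r$. The Jacobian method~\cite{BMS13,ASSS16} finds an affine subspace of dimension $r$ on which the $T_i$ remain independent. Then $f$ does not vanish on this subspace, and a grid in $r$ variables detects it. This argument says nothing about limits. For instance, $x_2+\eps x_1$ is nonconstant on the line $x_2=0$ for every $\eps \neq 0$, but its limit vanishes there.

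We keep a different piece of information, namely the differential equation
\[
\dd f \wedge \Omega = 0 \, , \qquad \text{where } \Omega = \ell_1\cdots\ell_N \, \frac{\dd T_1}{T_1}\wedge\dots\wedge\frac{\dd T_r}{T_r} \, .
\]
The coefficients of $\Omega$ are polynomials of degree at most $N$, whatever the exponents in the $T_i$ are. Since the equation is linear in $\Omega$, we can rescale $\Omega$ to have norm one and pass to the limit (Section~\ref{sec:forms}). The limit form need not come from any products of affine forms. Nevertheless, a uniqueness argument shows that a nonzero solution of the limit equation cannot vanish on a subspace that is transversal to the form (Section~\ref{sec:restrictions}). This takes the place of algebraic independence. All the products are handled in one step, which is why the exponent is linear in $k$.

It remains to find a point at which the limit form is nonzero. As in the work of Dutta, Dwivedi, and Saxena on exact depth-four circuits~\cite{DDS21b}, we divide a Jacobian minor by the product of the factors and expand the quotient in a power series. We show that the lowest term of the limit series has at most $\binom{N}{r}^2$ independent derivatives (Section~\ref{sec:proof}). A Wronskian then bounds the multiplicity of this term along a fixed curve (Section~\ref{sec:wronskians}).

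\section{Wronskians and spaces of partial derivatives}\label{sec:wronskians}

We work over $\C$ until the last paragraph of the proof of Theorem~\ref{th:main}, and we write $x = (x_1,\dots,x_n)$. If $F(t)$ is holomorphic near $0$, then $\ord F$ denotes its order of vanishing at $0$.

\begin{definition}
The \emph{Wronskian} of functions $F_1,\dots,F_m$ that are holomorphic near $0$ is the determinant of the matrix $\bigl(F_i^{(j)}\bigr)$, where $1 \le i \le m$ and $0 \le j < m$.
\end{definition}

We will use the following classical fact twice.

\begin{theorem}[see~\cite{Boc00}]\label{th:wronskian}
If $F_1,\dots,F_m$ are holomorphic near $0$ and linearly independent over $\C$, then their Wronskian is not identically zero.
\end{theorem}

\begin{definition}
For $h \in \C[x]$, we denote by $\rho(h)$ the dimension of the space spanned by $h$ and its partial derivatives of all orders.
\end{definition}

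\begin{lemma}\label{le:rho}
The function $\rho$ satisfies the following statements.
\begin{enumerate}
\item We have $\rho(h_1+h_2) \le \rho(h_1)+\rho(h_2)$.
\item If $h$ is a polynomial of degree at most $m$ in $r$ linear forms, then $\rho(h) \le \binom{m+r}{r}$.
\item If polynomials $h_\nu$ of degree at most $m$ converge to $h$ and $\rho(h_\nu) \le R$ for all $\nu$, then $\rho(h) \le R$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim holds because differentiation is linear. For the second, the polynomials of degree at most $m$ in $r$ given linear forms make up a space of dimension at most $\binom{m+r}{r}$ that is closed under differentiation. For the third, $\rho(h)$ is the rank of a finite matrix whose entries are linear in the coefficients of $h$, so the condition $\rho(h) \le R$ is the vanishing of some minors.
\end{proof}

Consider the curve
\[
L(t) \coloneqq \bigl(\log(1+t),\log(1+2t),\dots,\log(1+nt)\bigr) \, ,
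\]
with the branches chosen so that $L(0)=0$. The next proposition is the estimate behind~\cite[Theorem~1.1]{BLM26}, where the method is traced back to work of Moura. Its proof is short, so we include it.

\begin{proposition}[\cite{BLM26}]\label{pr:log}
If $h \in \C[x]$ is nonzero and $\rho(h) \le R$, then $\ord h(L(t)) < nR^2$.
\end{proposition}

\begin{proof}
Let $V$ be the space spanned by $h$ and its derivatives, and let $h_1 = h, h_2,\dots,h_m$ be a basis of $V$, so that $m \le R$. Put $F_i(t) \coloneqq h_i(L(t))$.

Analytic continuation along a loop that winds once around $-1/l$, and around no other singular point, adds $2\pi\sqrt{-1}$ to the $l$th coordinate of $L$ and preserves the other coordinates. A polynomial $g$ with $g(L(t)) \equiv 0$ therefore vanishes on $2\pi\sqrt{-1}\,\Z^n$, which forces $g=0$. Hence $F_1,\dots,F_m$ are linearly independent, and their Wronskian $W$ is nonzero by Theorem~\ref{th:wronskian}.

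Define differential operators in $x$, with coefficients that depend only on $t$, by
\[
P_0 \coloneqq 1 \, , \qquad P_{j+1} \coloneqq \frac{\partial P_j}{\partial t} + \Bigl(\sum_{l=1}^{n}\frac{l}{1+lt}\,\frac{\partial}{\partial x_l}\Bigr)P_j \, .
\]
The chain rule gives $F_i^{(j)}(t) = (P_jh_i)(L(t))$. By induction, each coefficient of $P_j$ is a linear combination of products of exactly $j$ factors of the form $(1+lt)^{-1}$. We have $W(t) = \Delta(t,L(t))$, where
\[
\Delta(t,x) \coloneqq \det\bigl((P_jh_i)(x)\bigr)_{1 \le i \le m,\ 0 \le j < m} \, .
\]
By Taylor's formula, a translation $x \mapsto x+c$ maps $V$ to itself. It is unipotent on $V$, since it changes a nonzero polynomial by terms of lower degree, and it commutes with every $P_j$. It follows that $\Delta(t,x+c) = \Delta(t,x)$ for all $c$, and so $W(t) = \Delta(t,0)$.

Consequently, $W$ is a linear combination of products of $\binom{m}{2}$ factors $(1+lt)^{-1}$. Multiplying it by $\prod_{l=1}^{n}(1+lt)^{\binom{m}{2}}$ gives a nonzero polynomial of degree at most $(n-1)\binom{m}{2}$. Thus $\ord W \le (n-1)\binom{m}{2}$. We conclude as in~\cite{VvdP75}. Every term of the determinant $W$ contains one of $F_1,F_1',\dots,F_1^{(m-1)}$, so
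\[
\ord F_1 \le m-1+\ord W \le m-1+(n-1)\binom{m}{2} < nR^2 \, . \qedhere
\]
\end{proof}

\section{Differential forms and their limits}\label{sec:forms}

This section attaches a differential equation to each polynomial in our class and shows that a limit of such polynomials satisfies a limit of the equations.

\begin{definition}
A \emph{polynomial $r$-form} is an expression $\Omega = \sum_{S}J_S\,\dd x_S$, where $S$ ranges over the $r$-element subsets of $\{1,\dots,n\}$, the \emph{coefficients} $J_S$ belong to $\C[x]$, and $\dd x_S \coloneqq \bigwedge_{j \in S}\dd x_j$. Its \emph{degree} is the largest degree of a coefficient. Its value $\Omega_p$ at a point $p \in \C^n$ is an alternating $r$-linear form on $\C^n$. We say that $\Omega$ is \emph{decomposable} if for every $p$ there are linear forms $\lambda_1,\dots,\lambda_r$ such that $\Omega_p = \lambda_1\wedge\dots\wedge\lambda_r$. The value $\Omega_p=0$ is allowed.
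\end{definition}

Wedge products indexed by a set are taken in increasing order. The alternating forms $\lambda_1\wedge\dots\wedge\lambda_r$ make up a closed set, since they are the solutions of the Pl\"ucker equations. We also recall the Jacobian criterion.

\begin{theorem}[see {\cite[Theorem~16.14]{Eis95}}]\label{th:jacobian}
Rational functions $R_1,\dots,R_r \in \C(x)$ are algebraically independent over $\C$ if and only if $\dd R_1\wedge\dots\wedge\dd R_r \neq 0$.
\end{theorem}

In the next lemma we divide out the high powers in a determinant of derivatives. This device is used for Jacobians in~\cite{ASSS16} and for Wronskians in~\cite{KPT15,KS20}. We allow arbitrary factors, in view of the appendix.

\begin{lemma}\label{le:form}
Let $g_1,\dots,g_N \in \C[x]$ be nonzero and let $T_i = \prod_{a}g_a^{\,e_{ia}}$ for $1 \le i \le k$, where $e_{ia} \in \Z$. Suppose that a nonconstant polynomial $g$ is algebraic over $\C(T_1,\dots,T_k)$. Then there are an integer $1 \le r \le k$ and constants $c_A$ such that the polynomial $r$-form
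\begin{equation}\label{eq:form}
\Omega = \sum_{\substack{A \subseteq \{1,\dots,N\} \\ |A|=r}} c_A \Bigl(\prod_{a \notin A}g_a\Bigr) \bigwedge_{a \in A}\dd g_a
\end{equation}
is nonzero, is decomposable, and satisfies $\dd g\wedge\Omega = 0$.
\end{lemma}

\begin{proof}
After renumbering, let $T_1,\dots,T_r$ be a maximal algebraically independent subfamily. Then $g$ is algebraic over $\C(T_1,\dots,T_r)$, and $r \ge 1$ because $g$ is not constant. Put
\[
\Omega \coloneqq g_1\cdots g_N\,\frac{\dd T_1}{T_1}\wedge\dots\wedge\frac{\dd T_r}{T_r} \, .
\]
Theorem~\ref{th:jacobian} shows that $\Omega \neq 0$ and $\dd g\wedge\Omega = 0$. Substituting $\dd T_i/T_i = \sum_a e_{ia}\,\dd g_a/g_a$ and expanding gives~\eqref{eq:form}, with $c_A = \det(e_{ia})_{i \le r,\,a \in A}$. The definition of $\Omega$ expresses $\Omega_p$ as a wedge of linear forms whenever no $g_a$ vanishes at $p$. Such points are dense, so $\Omega$ is decomposable by continuity.
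\end{proof}

\begin{lemma}\label{le:limit}
Suppose that polynomials $f_\nu$ converge to a polynomial $f$ coefficient by coefficient. Let $\Omega_\nu$ be nonzero decomposable polynomial $r$-forms of bounded degree such that $\dd f_\nu\wedge\Omega_\nu = 0$. Then, after multiplying the $\Omega_\nu$ by nonzero constants and passing to a subsequence, they converge to a nonzero decomposable polynomial $r$-form $\Omega$ that satisfies $\dd f\wedge\Omega = 0$.
\end{lemma}

\begin{proof}
The forms $\Omega_\nu$ lie in a space of finite dimension. Fix a norm on this space and rescale them to have norm one. A subsequence converges to a form $\Omega$ of norm one. For every $p$, the value $\Omega_p$ is a limit of wedges of linear forms, so it is such a wedge as well. Finally, for each monomial $x^\beta$ and each set $S$, the coefficient of $x^\beta\,\dd x_S$ in $\dd f_\nu\wedge\Omega_\nu$ is a fixed bilinear function of $\Omega_\nu$ and of the coefficients of $f_\nu$ in degree at most $|\beta|+1$. It vanishes for all $\nu$, and hence it vanishes in the limit.
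\end{proof}

\begin{example}\label{ex:limits}
Let $T_1 = x_1$ and $T_2 = x_1+\eps x_2$. Both polynomials tend to $x_1$, and $(T_2-T_1)/\eps = x_2$ is not algebraic over $\C(x_1)$. So the limits of the products do not account for all the limits of their combinations. The form $\dd T_1\wedge\dd T_2$, on the other hand, becomes $\dd x_1\wedge\dd x_2$ after rescaling and retains both variables.

In Example~\ref{ex:kumar} we have $r=1$ and $\Omega = \dd T_\eps$. The forms $\eps^{-1}\dd T_\eps$ tend to $\dd(\lambda_1^q+\dots+\lambda_s^q)$, while the affine factors of $T_\eps$ all tend to $1$. Thus the limit form cannot in general be recovered by substituting the limits of the factors into~\eqref{eq:form}.
\end{example}

\section{Two lemmas about restrictions}\label{sec:restrictions}

We now show that a nonzero solution of $\dd f\wedge\Omega = 0$ is easy to detect once we know a point where $\Omega$ does not vanish. The first lemma is a polynomial version of uniqueness for a noncharacteristic Cauchy problem.

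\begin{lemma}\label{le:cauchy}
Let $f \in \C[x]$ be nonzero and let $\Omega$ be a polynomial $r$-form with $\dd f\wedge\Omega = 0$. Suppose that $p,v_1,\dots,v_r \in \C^n$ satisfy $\Omega_p(v_1,\dots,v_r) \neq 0$. Then $f(p+u_1v_1+\dots+u_rv_r)$ is a nonzero polynomial in $u_1,\dots,u_r$.
\end{lemma}

\begin{proof}
The vectors $v_i$ are linearly independent. Complete them to a basis, and let $(u,y) = (u_1,\dots,u_r,y_1,\dots,y_{n-r})$ be the corresponding affine coordinates with origin $p$. We have to show that $f(u,0) \neq 0$. This is clear if $r=n$, so assume that $r<n$.

Let $K(u,y)$ be the coefficient of $\dd u_1\wedge\dots\wedge\dd u_r$ in $\Omega$. By assumption, $K(0,0) \neq 0$. For every $j$, the vanishing of the coefficient of $\dd y_j\wedge\dd u_1\wedge\dots\wedge\dd u_r$ in $\dd f\wedge\Omega$ is an identity
\begin{equation}\label{eq:pde}
K\,\frac{\partial f}{\partial y_j} = \sum_{i=1}^{r}K_{ij}\,\frac{\partial f}{\partial u_i} \, ,
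\end{equation}
where the polynomials $K_{ij}$ are coefficients of $\Omega$ up to sign. Write $f = f_m+f_{m+1}+\cdots$, where $f_i$ is homogeneous of degree $i$ in $y$ and $f_m \neq 0$. Suppose that $m \ge 1$. Every term on the right-hand side of~\eqref{eq:pde} has degree at least $m$ in $y$. Comparing the terms of degree $m-1$ gives
\[
K(u,0)\,\frac{\partial f_m}{\partial y_j} = 0 \, .
\]
Since $K(u,0)$ is a nonzero polynomial, all the derivatives $\partial f_m/\partial y_j$ vanish. Euler's identity then yields $mf_m = 0$, a contradiction. Therefore $m=0$.
\end{proof}

The second lemma chooses the directions $v_i$. We take them from the osculating spaces of the moment curve, as in the subspace designs of Guruswami and Kopparty~\cite{GK16}. Let
\[
\mu(w) \coloneqq (w,w^2,\dots,w^n)
\]
and, for $k,D \ge 1$, define
\begin{equation}\label{eq:grid}
\cG \coloneqq \Bigl\{\, \sum_{i=1}^{k}u_i\,\mu^{(i)}(w) \;:\; w \in \{0,\dots,nk\},\ u_1,\dots,u_k \in \{0,\dots,D\} \Bigr\} \, .
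\end{equation}
Here and below we use the fact that a nonzero polynomial cannot vanish on a grid if, for each variable, the corresponding side has more points than the degree in that variable.

\begin{lemma}\label{le:grid}
Let $f \in \C[x]$ be nonzero and of degree at most $D$. Let $\Omega$ be a decomposable polynomial $r$-form with $1 \le r \le k$ and $\dd f\wedge\Omega = 0$. If $\Omega_p \neq 0$, then $f$ is nonzero at some point of $p+\cG$.
\end{lemma}

\begin{proof}
Write $\Omega_p = \lambda_1\wedge\dots\wedge\lambda_r$. The linear forms $\lambda_j$ are independent, and so are the coordinates $1,2w,\dots,nw^{n-1}$ of $\mu'(w)$. Hence the $r$ polynomials $\lambda_j(\mu'(w))$ are linearly independent. Their Wronskian is
\[
\det\bigl(\lambda_j(\mu^{(i)}(w))\bigr)_{1 \le i,j \le r} = \Omega_p\bigl(\mu'(w),\dots,\mu^{(r)}(w)\bigr) \, .
\]
By Theorem~\ref{th:wronskian}, this is a nonzero polynomial in $w$. Its degree is at most $nk$, so it is nonzero at some $w \in \{0,\dots,nk\}$. For this $w$, Lemma~\ref{le:cauchy} shows that $f\bigl(p+\sum_{i \le r}u_i\mu^{(i)}(w)\bigr)$ is a nonzero polynomial in $u_1,\dots,u_r$. It has degree at most $D$, so it does not vanish on $\{0,\dots,D\}^r$. Taking $u_i=0$ for $i>r$ gives the required point.
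\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

It remains to hit the coefficients of the limit form. For $1 \le r \le N$, let $\cJ(N,r)$ be the set of all polynomials
\begin{equation}\label{eq:minor}
\sum_{\substack{A \subseteq \{1,\dots,N\} \\ |A|=r}} c_A\prod_{a \notin A}\ell_a \, ,
\end{equation}
where $c_A \in \C$ and $\ell_1,\dots,\ell_N$ are nonzero affine forms. This set is closed under multiplication by constants, and its elements have degree at most $N-r$. If the factors $g_a$ in~\eqref{eq:form} are affine, then the forms $\dd g_a$ have constant coefficients, so every coefficient of $\Omega$ belongs to $\cJ(N,r)$.

Along a convergent sequence in $\cJ(N,r)$, the constants $c_A$ may be unbounded and the hyperplanes $\ell_a=0$ may collide or move to infinity. The next lemma gives a property that survives all of this.

\begin{lemma}\label{le:lowest}
Let $J$ be a nonzero limit of $\cJ(N,r)$. Then there is a product $P$ of $N$ nonzero affine forms with the following property. For every $b \in \C^n$ with $P(b) \neq 0$, the nonzero homogeneous component $h$ of lowest degree in $J(b+x)$ satisfies
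\[
\rho(h) \le \binom{N}{r}^2 \, .
\]
\end{lemma}

\begin{proof}
Let $J_\nu \to J$, where $J_\nu$ is given by~\eqref{eq:minor} with constants $c_{A,\nu}$ and forms $\ell_{a,\nu}$. By changing the constants, we may assume that the coefficient vector of each $\ell_{a,\nu}$ has norm one. After passing to a subsequence, each $\ell_{a,\nu}$ converges to a nonzero affine form. Let $P_\nu \coloneqq \prod_a\ell_{a,\nu}$ and let $P$ be the limit of $P_\nu$.

Fix $b$ with $P(b) \neq 0$ and discard the finitely many $\nu$ for which $P_\nu(b)=0$. Let $m \le N-r$ be the degree of $h$. Denote by $h_\nu$ the homogeneous component of degree $m$ in the Taylor series at $x=0$ of
\begin{equation}\label{eq:quotient}
\frac{J_\nu(b+x)}{P_\nu(b+x)} = \sum_{|A|=r}\frac{c_{A,\nu}}{\prod_{a \in A}\bigl(\ell_{a,\nu}(b)+\lambda_{a,\nu}(x)\bigr)} \, ,
\end{equation}
where $\lambda_{a,\nu}$ is the linear part of $\ell_{a,\nu}$. On the right-hand side, the term indexed by $A$ is a power series in the $r$ linear forms $\lambda_{a,\nu}$, $a \in A$. Parts (1) and (2) of Lemma~\ref{le:rho} therefore give
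\[
\rho(h_\nu) \le \binom{N}{r}\binom{m+r}{r} \le \binom{N}{r}^2 \, .
\]
Each Taylor coefficient of the left-hand side of~\eqref{eq:quotient} is a fixed polynomial in $1/P_\nu(b)$ and in the coefficients of $J_\nu$ and $P_\nu$. Hence $h_\nu$ converges to the component of degree $m$ of $J(b+x)/P(b+x)$. As $J(b+x)$ has no terms of degree less than $m$, this component equals $h/P(b)$. Part (3) of Lemma~\ref{le:rho} completes the proof.
\end{proof}

Given $1 \le k \le N$, put
\[
M \coloneqq \sum_{r=0}^{k}\binom{N}{r} \le (\ee N/k)^k \qquad \text{and} \qquad B \coloneqq nM^4 \, .
\]
Let $\gamma(t)$ be the Taylor polynomial of degree $B$ of the curve $L(t)$. Its $j$th coordinate is $\sum_{i=1}^{B}(-1)^{i-1}(jt)^i/i$. We define
\begin{equation}\label{eq:base}
\cP \coloneqq \bigl\{\, \mu(\alpha)+z\,\gamma(t) \;:\; 0 \le \alpha \le nN,\ 0 \le z \le N,\ 0 \le t \le NB \,\bigr\} \, ,
\end{equation}
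where $\alpha$, $z$, and $t$ are integers.

\begin{lemma}\label{le:base}
If $1 \le r \le k$, then every nonzero limit $J$ of $\cJ(N,r)$ is nonzero at some point of $\cP$.
\end{lemma}

\begin{proof}
Let $P$ be given by Lemma~\ref{le:lowest}. A nonzero affine form restricts to a nonzero polynomial of degree at most $n$ on the curve $\mu$. Hence $P(\mu(\alpha)) \neq 0$ for some $\alpha \in \{0,\dots,nN\}$. Put $b \coloneqq \mu(\alpha)$, let $h$ be the lowest nonzero homogeneous component of $J(b+x)$, and let $m$ be its degree.

We have $\rho(h) \le M^2$, so Proposition~\ref{pr:log} gives $\ord h(L(t)) < B$. Since $h(\gamma(t))$ and $h(L(t))$ agree modulo $t^{B+1}$, the polynomial $h(\gamma(t))$ is nonzero. It is the coefficient of $z^m$ in $J(b+z\gamma(t))$. The latter is therefore a nonzero polynomial, of degree at most $N$ in $z$ and at most $NB$ in $t$. It does not vanish on the grid of pairs $(z,t)$ used in~\eqref{eq:base}.
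\end{proof}

We can now put the pieces together, starting with the more general statement.

\begin{proof}[Proof of Theorem~\ref{th:general}]
We claim that the sumset $\cH \coloneqq \cP+\cG$ of~\eqref{eq:base} and~\eqref{eq:grid} is a hitting set. Let $f$ be a nonzero polynomial of degree at most $D$, and suppose that $f_\nu \to f$ with $f_\nu \in \cA(n,N,k)$. If $f$ is constant, there is nothing to prove. Otherwise, $f_\nu$ is nonconstant for all large $\nu$, and Lemma~\ref{le:form} provides a nonzero decomposable $r_\nu$-form $\Omega_\nu$ with $\dd f_\nu\wedge\Omega_\nu = 0$ and $1 \le r_\nu \le k$. Pass to a subsequence on which $r_\nu$ has a constant value $r$. The coefficients of $\Omega_\nu$ belong to $\cJ(N,r)$, so their degrees are bounded.

By Lemma~\ref{le:limit}, there is a nonzero decomposable $r$-form $\Omega$ such that $\dd f\wedge\Omega = 0$ and all the coefficients of $\Omega$ are limits of $\cJ(N,r)$. Applying Lemma~\ref{le:base} to a nonzero coefficient, we obtain $p \in \cP$ with $\Omega_p \neq 0$. By Lemma~\ref{le:grid}, $f$ is nonzero at some point of $p+\cG \subseteq \cH$. This proves the claim.

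The number of points satisfies
\[
|\cH| \le (nN+1)(N+1)(NB+1)(nk+1)(D+1)^k \le 16\,n^3kN^3M^4(D+1)^k \, ,
\]
and the stated bound follows from $M \le (\ee N/k)^k$. The coordinates of the points of $\cP$ are rational numbers whose denominators divide $B!$, and their bit length is $O(B\log(nNB))$. The points of $\cG$ have integer coordinates of bit length $O(n\log(2nk)+\log D)$. Evaluating the formulas~\eqref{eq:grid} and~\eqref{eq:base} thus takes time polynomial in the bound on $|\cH|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\cH$ be the set of Theorem~\ref{th:general} for $N=kd$ and $D=d$. Since $d+1 \le 2d$, we have
\[
|\cH| \le 16\,k^4(2\ee^4)^k\,n^3d^{5k+3} \le n^3(3d)^{5k+5} \, .
\]
The last step uses $k^4 \le 13\cdot 2.2^k$, $4.4\,\ee^4 < 3^5$, and $16\cdot 13 < 3^5$.

Suppose first that $\K=\C$. Every polynomial~\eqref{eq:circuit} belongs to $\cA(n,kd,k)$: take for the $T_i$ the $k$ products, replacing any product that is zero by $1$. The polynomials~\eqref{eq:circuit} form the image of a polynomial map, which is a constructible set, so its Zariski closure and its Euclidean closure coincide. Every element of $X(n,d,k)$ is therefore a limit of $\cA(n,kd,k)$ of degree at most $d$, and $\cH$ is a hitting set.

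Now let $\K$ be any field of characteristic zero. The polynomial map above has rational coefficients. Hence the ideal of $X(n,d,k)$ is generated by polynomials over $\Q$ that do not depend on $\K$. Add to them the linear equations $f(p)=0$, $p \in \cH$, in the coefficients of $f$. We have shown that $f=0$ is the only complex solution of this system. By the Nullstellensatz, a power of each coefficient of $f$ lies in the ideal generated by the system over $\C$, and hence also over $\Q$. So $f=0$ is the only solution over the algebraic closure of $\K$.
\end{proof}

\begin{remark}
The border is often defined by requiring that $f+\eps g$ has the form~\eqref{eq:circuit} over $\K(\eps)$ for some $g \in \K[\eps][x]$. Every equation of $X(n,d,k)$ then vanishes on $f+\eps g$, and setting $\eps=0$ shows that $f \in X(n,d,k)$. Theorem~\ref{th:main} therefore covers this definition as well.
\end{remark}

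\begin{thebibliography}{BLM{\textsuperscript{+}}26}

\bibitem[ASSS16]{ASSS16}
M.~Agrawal, C.~Saha, R.~Saptharishi, and N.~Saxena.
\newblock Jacobian hits circuits: Hitting sets, lower bounds for depth-$D$ occur-$k$ formulas and depth-3 transcendence degree-$k$ circuits.
\newblock {\em SIAM J. Comput.}, 45(4):1533--1562, 2016.

\bibitem[BLM{\textsuperscript{+}}26]{BLM26}
S.~Bhardwaj, F.~Lakhani, P.~Mukhopadhyay, R.~Saptharishi, P.~Shastri, and A.~K. Sinhababu.
\newblock Hitting sets from derivations: Waring rank and noncommutative ABPs.
\newblock arXiv:2609.34436, 2026.

\bibitem[BMS13]{BMS13}
M.~Beecken, J.~Mittmann, and N.~Saxena.
\newblock Algebraic independence and blackbox identity testing.
\newblock {\em Inform. and Comput.}, 222:2--19, 2013.

\bibitem[B{\^o}c00]{Boc00}
M.~B{\^o}cher.
\newblock The theory of linear dependence.
\newblock {\em Ann. of Math.}, 2(1):81--96, 1900.

\bibitem[DDS21a]{DDS21a}
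P.~Dutta, P.~Dwivedi, and N.~Saxena.
\newblock Demystifying the border of depth-3 algebraic circuits.
\newblock In {\em Proceedings of the 62nd IEEE Symposium on Foundations of Computer Science (FOCS)}, 2021.

\bibitem[DDS21b]{DDS21b}
P.~Dutta, P.~Dwivedi, and N.~Saxena.
\newblock Deterministic identity testing paradigms for bounded top-fanin depth-4 circuits.
\newblock In {\em Proceedings of the 36th Computational Complexity Conference (CCC)}, 2021.

\bibitem[DL25]{DL25}
P.~Dutta and V.~Lysikov.
\newblock Recent advances in debordering methods.
\newblock arXiv:2510.13049, 2025.

\bibitem[DS07]{DS07}
Z.~Dvir and A.~Shpilka.
\newblock Locally decodable codes with two queries and polynomial identity testing for depth 3 circuits.
\newblock {\em SIAM J. Comput.}, 36(5):1404--1434, 2007.

\bibitem[Eis95]{Eis95}
D.~Eisenbud.
\newblock {\em Commutative Algebra with a View Toward Algebraic Geometry}, volume 150 of {\em Grad. Texts in Math.}
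\newblock Springer, New York, 1995.

\bibitem[FS18]{FS18}
M.~A. Forbes and A.~Shpilka.
\newblock A PSPACE construction of a hitting set for the closure of small algebraic circuits.
\newblock In {\em Proceedings of the 50th ACM Symposium on Theory of Computing (STOC)}, 2018.

\bibitem[FSS14]{FSS14}
M.~A. Forbes, R.~Saptharishi, and A.~Shpilka.
\newblock Hitting sets for multilinear read-once algebraic branching programs, in any order.
\newblock In {\em Proceedings of the 46th ACM Symposium on Theory of Computing (STOC)}, 2014.

\bibitem[GK16]{GK16}
V.~Guruswami and S.~Kopparty.
\newblock Explicit subspace designs.
\newblock {\em Combinatorica}, 36(2):161--185, 2016.

\bibitem[GSS19]{GSS19}
Z.~Guo, N.~Saxena, and A.~Sinhababu.
\newblock Algebraic dependencies and PSPACE algorithms in approximative complexity over any field.
\newblock {\em Theory Comput.}, 15, 2019.

\bibitem[HS80]{HS80}
J.~Heintz and C.-P. Schnorr.
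\newblock Testing polynomials which are easy to compute.
\newblock In {\em Proceedings of the 12th ACM Symposium on Theory of Computing (STOC)}, 1980.

\bibitem[KPT15]{KPT15}
P.~Koiran, N.~Portier, and S.~Tavenas.
\newblock A Wronskian approach to the real $\tau$-conjecture.
\newblock {\em J. Symbolic Comput.}, 68(2):195--214, 2015.

\bibitem[KS01]{KS01}
A.~R. Klivans and D.~Spielman.
\newblock Randomness efficient identity testing of multivariate polynomials.
\newblock In {\em Proceedings of the 33rd ACM Symposium on Theory of Computing (STOC)}, 2001.

\bibitem[KS07]{KS07}
N.~Kayal and N.~Saxena.
\newblock Polynomial identity testing for depth 3 circuits.
\newblock {\em Comput. Complexity}, 16(2):115--138, 2007.

\bibitem[KS20]{KS20}
P.~Koiran and M.~Skomra.
\newblock Intersection multiplicity of a sparse curve and a low-degree curve.
\newblock {\em J. Pure Appl. Algebra}, 224(7), 2020.

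\bibitem[KST26]{KST26}
N.~Kaplan, A.~Shpilka, and Y.~Tal.
\newblock PIT and reconstruction for sums of powers.
\newblock arXiv:2611.07106, 2026.

\bibitem[Kum20]{Kum20}
M.~Kumar.
\newblock On the power of border of depth-3 arithmetic circuits.
\newblock {\em ACM Trans. Comput. Theory}, 12(1), 2020.

\bibitem[Mul17]{Mul17}
K.~D. Mulmuley.
\newblock Geometric complexity theory V: Efficient algorithms for Noether normalization.
\newblock {\em J. Amer. Math. Soc.}, 30(1):225--309, 2017.

\bibitem[SS12]{SS12}
N.~Saxena and C.~Seshadhri.
\newblock Blackbox identity testing for bounded top-fanin depth-3 circuits: The field doesn't matter.
\newblock {\em SIAM J. Comput.}, 41(5):1285--1298, 2012.

\bibitem[SV18]{SV18}
S.~Saraf and I.~Volkovich.
\newblock Black-box identity testing of depth-4 multilinear circuits.
\newblock {\em Combinatorica}, 38(5):1205--1238, 2018.

\bibitem[VvdP75]{VvdP75}
M.~Voorhoeve and A.~J. van~der Poorten.
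\newblock Wronskian determinants and the zeros of certain functions.
\newblock {\em Indag. Math.}, 78(5):417--424, 1975.

\end{thebibliography}

\appendix

\section{Sparse factors}\label{app:sparse}

The lemmas of Sections~\ref{sec:forms} and~\ref{sec:restrictions} do not require the factors to be affine. Here we apply them to the depth-four circuits of bounded occurrence studied in~\cite{ASSS16}. The factorization of the Jacobian minors below comes from that paper, and the substitution that hits sparse polynomials is standard (compare~\cite{KS01}). What we add is the passage to limits.

\begin{theorem}\label{th:sparse}
Let $1 \le k \le N$ and $c,s,\delta,D \ge 1$. Consider the complex polynomials that are algebraic over some field $\C(T_1,\dots,T_k)$ with $T_i = \prod_{a=1}^{N}g_a^{\,e_{ia}}$ and $e_{ia} \in \Z$, where each $g_a$ is a nonzero polynomial with at most $s$ monomials and degree at most $\delta$, and each variable occurs in at most $c$ of the $g_a$. Their limits of degree at most $D$ have an explicit hitting set of size $\poly(n,N,\delta,s^{ck})\,(D+1)^k$.
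\end{theorem}

\begin{proof}
Put $\sigma \coloneqq s^{ck}$ and $E \coloneqq N\delta$. Call a polynomial \emph{sparse} if it has at most $\sigma$ monomials and degree at most $E$. The form~\eqref{eq:form} has degree at most $E$. Consider its coefficient $J_S$, and let $I$ be the set of indices $a$ such that $g_a$ contains a variable $x_j$ with $j \in S$. Then $|I| \le ck$, and only the sets $A \subseteq I$ contribute to $J_S$. Hence $J_S = Q\prod_{a \notin I}g_a$, where
\[
Q \coloneqq \sum_{A \subseteq I,\ |A|=r} c_A \det\Bigl(\frac{\partial g_a}{\partial x_j}\Bigr)_{a \in A,\,j \in S}\ \prod_{a \in I\setminus A}g_a \, .
\]
The operator $x_j\,\partial/\partial x_j$ creates no new monomials. So every monomial of $Q\prod_{j \in S}x_j$ is a product of one monomial from each $g_a$, $a \in I$, and $Q$ is sparse. Adding factors equal to $1$ if necessary, we see that $J_S$ is a product of $N+1$ sparse polynomials.

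A nonzero limit of such products is again such a product. Indeed, write the terms of the sequence as $\kappa_\nu\,q_{0,\nu}\cdots q_{N,\nu}$, where $\kappa_\nu \in \C$ and the factors are sparse and have norm one. Along a subsequence, each factor converges to a nonzero sparse polynomial. The product of these limits is nonzero, so $\kappa_\nu$ converges too.

Now let $f$ be a nonconstant limit of degree at most $D$. As in the proof of Theorem~\ref{th:general}, Lemmas~\ref{le:form} and~\ref{le:limit} give a nonzero decomposable $r$-form $\Omega$ of degree at most $E$ with $1 \le r \le k$ and $\dd f\wedge\Omega = 0$. By the previous paragraph, a nonzero coefficient $J$ of $\Omega$ is a product $q_0\cdots q_N$ of sparse polynomials.

Give the variable $x_j$ the weight $(E+1)^{j-1}$. Distinct monomials of degree at most $E$ then have distinct weights, all smaller than $(E+1)^n$. In each $q_a$, select one monomial and form the differences between its weight and the weights of the other monomials of $q_a$. This produces at most $(N+1)\sigma$ nonzero integers, each with at most $nE$ prime divisors. Among the first $(N+1)\sigma nE+1$ primes there is therefore a prime $\pi$ that divides none of them.

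Let $w_j \in \{0,\dots,\pi-1\}$ be the residue of $(E+1)^{j-1}$ modulo $\pi$. Under the substitution $x_j = t^{w_j}$, the selected monomial of each $q_a$ is not cancelled. Thus $J$ becomes a nonzero polynomial in $t$ of degree at most $E\pi$, and it is nonzero at some $t \in \{1,\dots,E\pi+1\}$. Let $\cP'$ be the set of all points $(t^{w_1},\dots,t^{w_n})$ obtained from these primes and these values of $t$. Its size and the bit length of its points are $\poly(n,N,\delta,\sigma)$. By Lemma~\ref{le:grid}, $f$ is nonzero at some point of $\cP'+\cG$.
\end{proof}

In a multilinear depth-four circuit of top fan-in $k$, the factors of each of the $k$ products have disjoint sets of variables. Theorem~\ref{th:sparse} applies with $c=k$ and $\delta=D=n$, and it gives a hitting set of size $(ns)^{O(k^2)}$ for the border of such circuits of size $s$. For the circuits themselves, polynomial-size hitting sets were first obtained by Saraf and Volkovich~\cite{SV18}.

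\end{document}
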